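\documentclass[reqno,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Ms}{{\mathbb M}^{2{\times}2}_{\rm sym}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\res}{\llcorner}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}
\let\O=\Omega

\begin{document}

\title[New global minimizers of the Griffith energy]{New global minimizers of the Griffith energy in planar elasticity}
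\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the classification of global Mumford--Shah minimizers does not carry over to the Griffith energy of planar linearized elasticity. For every Hooke tensor, two half-planes which rotate with respect to each other and are joined by a straight ligament of suitable width and direction form a minimizer among all cracks. This follows from a sharp inequality between elastic energy and crack length. It implies that flatness and smallness of the elastic energy do not force a minimizing crack to be regular. In the isotropic case, we prove that this hinge and the line are the only global minimizers which are flat at infinity. We also construct a second new global minimizer, whose crack disconnects the plane although its stress does not vanish.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent In Griffith's theory of brittle fracture \cite{G}, a crack advances when the elastic energy that it releases pays for the new surface. Francfort and Marigo \cite{FM} (see also \cite{BFM}) turned this balance into a minimization principle in which the shape of the crack is an unknown. For a planar linearly elastic body occupying an open set $\O$, and in suitable units, the quantity to be minimized is
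\begin{equation}\label{eq:griffith}
\E(u,K;\O):=\int_{\O\setminus K}\CC e(u):e(u)\,dx+\HH^1(K\cap\O).
\end{equation}
Here $K$ is the crack, $u:\O\setminus K\to\R^2$ is the displacement, $e(u)$ is the symmetric part of $\nabla u$, and $\CC$ is the Hooke tensor.

Fine information on cracks is obtained by blow-up. This is how the energy release rate of an arbitrary crack increment is computed in \cite{CFM} at the tip of a straight crack, and by Babadjian, Chambolle and Lemenant \cite{BCL} at the tip of a non smooth connected one. When $(u,K)$ minimizes \eqref{eq:griffith}, its rescalings around fixed or moving points converge, up to subsequences, to \emph{global minimizers} in the sense of Bonnet \cite{B,LL}. These describe everything that a minimizing crack can look like at small scales, and a central problem of the theory is to find them.

In anti-plane elasticity $u$ is scalar and \eqref{eq:griffith} becomes the Mumford--Shah functional. The problem is now solved in that case: the crack of a global minimizer is empty, a line, a propeller (three half-lines meeting at $120$ degrees) or a half-line. Bonnet \cite{B} proved this for connected cracks, and the minimality of the crack-tip is due to Bonnet and David \cite{BD}. David and L\'eger \cite{DL} showed that, for any global minimizer,
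\begin{itemize}
\item[(a)] $K$ has at most one unbounded connected component;
\item[(b)] if $K$ disconnects the plane, then $K$ is a line or a propeller and the elastic energy vanishes.
\end{itemize}
Starting from (a) and (b), Deangelis \cite{De} recently excluded bounded components, thereby proving the Mumford--Shah conjecture (see also \cite{O}). The passage from the classification to regularity uses the $\e$-regularity theorem (see \cite{AFP,D}):
\begin{itemize}
\item[(c)] if the flatness and the normalized elastic energy of a minimizer are small in a ball centered on $K$, then $K$ is a $\mathcal C^1$ arc crossing a smaller concentric ball.
\end{itemize}

In planar elasticity, the results obtained so far agree with the scalar picture. The monotonicity formula which was missing in \cite{BCL} has been found by Labourie, Lemenant and Nahon \cite{LLN}. They deduce that a global minimizer with a nonempty \emph{connected} crack is a line, a propeller or the opening crack-tip. To our knowledge, no other global minimizer has been proposed. An $\e$-regularity theorem is known when the crack is connected \cite{BIL}, when it separates the ball \cite{LL2}, or when the jump of $u$ is large all along it \cite{FLS}. Friedrich, Labourie and Stinson point out in \cite[Section 2.2]{FLS} that their proof does not give statement (c).

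We prove here that (a), (b) and (c) are all false in planar elasticity, and hence so is the classification. The reason is that infinitesimal rotations store no energy. If the two sides of a straight crack rotate with respect to each other, the jump may vanish linearly at one point. Healing the crack on a length $\delta$ around that point saves $\delta$, and only costs an elastic energy of order $\delta^2$. The difficulty is to determine the best configuration when arbitrary cracks are allowed to compete.

\subsection{Main results}

The main results are Theorems \ref{thm:hinge}, \ref{thm:flat} and \ref{thm:sep}, in Sections \ref{sec:hinge}, \ref{sec:flat} and \ref{sec:sep} respectively.

\subsubsection{First result.} Theorem \ref{thm:hinge} holds for every Hooke tensor, in suitable axes. For each $\omega\neq0$ it provides an explicit minimizer $(u_\omega,K_\omega)$, which we call the \emph{hinge}. Its crack consists of two collinear half-lines,
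$$K_\omega=\{(x_1,0):|x_1|\geq a\},\qquad a=\frac1{4\kappa\omega^2},$$
where $\kappa>0$ is an explicit elastic constant. The two half-planes rotate at infinity by the angles $\pm\omega/2$, and the total elastic energy is $a$. Minimality holds against all compactly supported perturbations, with no restriction on the regularity or the topology of the competing crack. This disproves (a). Seen from far away the hinge is a line with almost no elastic energy, which disproves (c).

The proof rests on a sharp inequality (Proposition \ref{prop:sharp}). If a crack coincides with the horizontal axis outside a ball and is shorter than it by $\delta>0$, then every displacement with relative rotation $\omega$ at infinity satisfies
$$\int_{\R^2}\CC e(v):e(v)\,dx\geq\kappa\,\omega^2\delta^2 .$$
The idea of measuring the holes of a crack by integrating the strain along lines which miss it is already used in \cite{LL}. To obtain the sharp constant we use all directions at once. An inequality of Reshetnyak type for the ray transform (see \cite{Sh}) bounds the elastic energy from below by an average of one-dimensional energies. The weight in this average turns out to be one for which a Crofton inequality is sharp on horizontal segments.

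\subsubsection{Second result.} Theorem \ref{thm:flat} shows that, for isotropic materials, the hinge is the only new object in the flat regime. A global minimizer whose blow-downs are lines is either a line or a hinge. Nothing is assumed on the number of components of the crack, or on the behavior of the displacement at infinity.

\subsubsection{Third result.} Adding the hinge to the scalar list is still not enough. Theorem \ref{thm:sep} gives, for isotropic materials, a global minimizer with finite and positive elastic energy, whose crack disconnects the plane and is asymptotic to a propeller. This disproves (b). The construction shows that a ligament is cheaper next to a triple junction than in the middle of a straight crack.

\medskip

Let us be clear about what is not proved. The new minimizers are limits of minimizers, but we do not claim that they occur as blow-ups at a fixed point. Whether a minimizing crack is always a locally finite union of $\mathcal C^1$ arcs remains open. Our results show that this cannot be proved through the scalar list of global minimizers. Also, as in the works on regularity quoted above, no non-interpenetration constraint is imposed, and the hinge violates that constraint on one of its two half-lines.

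\medskip

Section \ref{sec:math} collects notation and tools, and Section \ref{sec:mech} defines minimizers and recalls what is known about them. The sharp inequality is proved in Section \ref{sec:bound}. Sections \ref{sec:hinge} to \ref{sec:sep} contain the three theorems, and a geometric lemma is left to the appendix.

\section{Mathematical preliminaries}\label{sec:math}

\subsection{General notation}

We write $B_r(x)$ for an open disc, $B_r=B_r(0)$, and $|A|$ for the Lebesgue measure of $A$. The horizontal axis $\Lambda=\R\times\{0\}$ is identified with $\R$, and $\Hp^\pm=\{\pm x_2>0\}$. With $x^\perp=(-x_2,x_1)$, a \emph{rigid movement} is a map $x\mapsto b+\alpha x^\perp$, and $\alpha\in\R$ is its \emph{rotation}. We set $\tau_\pm=(-1/2,\pm\sqrt3/2)$ and $Y=\R_+e_1\cup\R_+\tau_+\cup\R_+\tau_-$. A \emph{propeller} is an isometric image of $Y$. Convergence of closed sets is always local Hausdorff convergence, and a \emph{blow-down} of $K$ is a limit of $K/r_n$ with $r_n\to\infty$.

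For $s\in\R$ let
$$t_s=(s,1),\qquad \pi_s(x)=x^\perp\cdot t_s=x_1-sx_2 .$$
Thus $\pi_s$ is the projection onto $\Lambda$ along $t_s$. If compact sets $Z_n$ are eventually contained in every neighborhood of a compact set $Z$, and if $s_n\to s$, then by outer regularity
\begin{equation}\label{eq:usc}
\limsup_{n\to\infty}|\pi_{s_n}(Z_n)|\leq|\pi_s(Z)|.
\end{equation}

\subsection{Korn's inequality and half-planes}\label{sec:korn}

Let $U$ be a bounded connected Lipschitz open set of diameter $r$, and let $e(u)\in L^2(U;\Ms)$. By Korn's inequality there is a rigid movement $\rho$, which we call \emph{associated} to $u$ in $U$, such that
$$\int_U|\nabla(u-\rho)|^2+r^{-2}|u-\rho|^2\,dx\leq C\int_U|e(u)|^2\,dx .$$
The constant depends only on the shape of $U$, and the rotation of $\rho$ can be taken to be the mean of $(\partial_1u_2-\partial_2u_1)/2$. Suppose that two such sets have diameters of order $r$ and contain a common disc of radius of order $r$. Then the associated rigid movements differ on them by at most $C\|e(u)\|_{L^2}$, and their rotations by at most $C\|e(u)\|_{L^2}/r$, the norm being taken on the union.

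We shall use two standard facts about a half-plane $\Hp$.

\begin{lem}\label{lem:cutoff}
Let $w$ be defined in $\Hp\setminus\ol{B_r}$, with $\nabla w\in L^2$. There are functions $w_n$ with bounded support such that $w_n=w$ in $B_n$ and $\nabla w_n\to\nabla w$ in $L^2$.
\end{lem}

\begin{proof}
Interpolate on $\Hp\cap(B_{2n}\setminus B_n)$ between $w$ and its mean value on that set. By Poincar\'e's inequality the cost tends to $0$. Then bring this constant to $0$ with a logarithmic cut-off, at arbitrarily small cost.
\end{proof}

\begin{lem}\label{lem:liouville}
If ${\rm div}\,\CC e(v)=0$ in $\Hp$ with zero traction on $\partial\Hp$, and if $\int_{B_r\cap\Hp}|e(v)|^2\,dx=o(r^2)$ as $r\to\infty$, then $e(v)=0$.
\end{lem}

\begin{proof}
Let $r\to\infty$ in the boundary estimate $\sup_{B_r\cap\Hp}|e(v)|^2\leq Cr^{-2}\int_{B_{2r}\cap\Hp}|e(v)|^2\,dx$.
\end{proof}

\subsection{The $H^{1/2}$ seminorm}

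For $h:\R\to\R$ we set
\begin{equation}\label{eq:seminorm}
[h]^2:=\frac1{2\pi}\iint\frac{|h(p)-h(p')|^2}{|p-p'|^2}\,dp\,dp' .
\end{equation}
This is the Dirichlet integral of the harmonic extension of $h$ to $\Hp^+$. If $h\in L^2$ and $\hat h(\eta)=\int h(p)e^{-i\eta p}\,dp$, it is also equal to $\frac1{2\pi}\int|\eta||\hat h|^2\,d\eta$. A function with $[h]<\infty$ is a limit of functions in $\mathcal C_c^\infty(\R)$, both for this seminorm and in $L^3_{\rm loc}$ modulo constants. If $h_I$ is the mean of $h$ on an interval $I$, then \eqref{eq:seminorm} gives
\begin{equation}\label{eq:poincare}
\int_I|h-h_I|^2\,dp\leq\pi|I|\,[h]^2 .
\end{equation}

\subsection{Generalized functions of bounded deformation}\label{sec:gsbd}

The space $GSBD^2(U)$ of \cite{DM} is only needed in Section \ref{sec:sep}. Its elements $v$ have a jump set $J_v$ of finite length and an approximate strain $e(v)\in L^2$. For every $t\neq0$ and almost every line parallel to $t$, the restriction of $v\cdot t$ to the line is locally in $SBV$, has derivative $e(v)t\cdot t$, and only jumps on $J_v$.

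We use the compactness theorem of \cite{CC}. Let $U$ be bounded, and let $\|e(v_n)\|_{L^2}+\HH^1(J_{v_n})$ be bounded. Along a subsequence, the set $F=\{|v_n|\to\infty\}$ has finite perimeter in $U$, and there is $v\in GSBD^2(U)$, vanishing on $F$, such that $v_n\to v$ a.e. in $U\setminus F$ and $e(v_n)\wto e(v)$ in $L^2(U\setminus F)$. Moreover, for every open $V\subset U$,
\begin{equation}\label{eq:CC}
\HH^1\big((J_v\cup\partial^*F)\cap V\big)\leq\liminf_{n\to\infty}\HH^1(J_{v_n}\cap V).
\end{equation}

\section{Description of the model}\label{sec:mech}

\noindent{\bf Elastic energy.} The Hooke tensor $\CC$ is a symmetric positive definite linear map on $\Ms$, and $W(e):=\CC e:e$. It is \emph{isotropic} if $\CC e=\lambda({\rm tr}\,e)I+2\mu e$, with $\mu>0$ and $\lambda+\mu>0$.

\step{Admissible pairs.} A \emph{pair} $(u,K)$ in an open set $\O$ consists of a relatively closed set $K\subset\O$ and of $u\in H^1_{\rm loc}(\O\setminus K;\R^2)$, with locally finite energy \eqref{eq:griffith}. A \emph{competitor} in a disc $B\subset\subset\O$ is a pair $(v,L)$ which coincides with $(u,K)$ outside $B$. It is \emph{topological} if any two points of $\O\setminus(K\cup B)$ which are separated by $K$ are also separated by $L$.

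\step{Minimizers.} Suppose that $K$ is the support of $\HH^1\res K$. The pair $(u,K)$ is an \emph{absolute minimizer} if $\E(u,K;B)\leq\E(v,L;B)$ for every disc $B\subset\subset\O$ and every competitor in $B$. It is a \emph{topological minimizer} if this holds for topological competitors. A \emph{global minimizer} is a topological minimizer in $\R^2$. These are the definitions of \cite{LL,LLN}. They are invariant under the \emph{rescaling by $r$ around $x$},
$$(u,K)\mapsto\big(r^{-1/2}u(x+r\,\cdot),(K-x)/r\big),$$
which divides the energy by $r$.

\step{Known properties.} The displacement of a topological minimizer solves ${\rm div}\,\CC e(u)=0$ outside $K$, and adding a circle to the crack shows that $\E(u,K;B_r(x))\leq2\pi r$. We shall also use the following results.
\begin{itemize}
\item[(P1)] \cite[Lemma 3.3 and Theorem 2.7]{LL} Let $(u_n,K_n)$ be topological minimizers in open sets which eventually contain each compact subset of $\O$. Then a subsequence converges to a topological minimizer $(u,K)$ in $\O$, in the following sense. We have $K_n\to K$, $\HH^1\res K_n\wto\HH^1\res K$, and $e(u_n)\to e(u)$ in $L^2_{\rm loc}(\O)$. In each component of $\O\setminus K$, $u_n$ converges to $u$ after subtraction of rigid movements, and by interior regularity this convergence is locally smooth.
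\item[(P2)] If $e(u)=0$, then $K$ is a one-dimensional minimal set \cite{LL}. Hence (see \cite{D,D2}) for $x\in K$ the ratio $\HH^1(K\cap B_r(x))/r$ is nondecreasing, and it is constant only if $K$ is a cone with vertex $x$. If moreover $\O=\R^2$ and $K\neq\emptyset$, then $K$ is a line or a propeller.
\item[(P3)] \cite{CFI,CCI,FLS2} Let $v\in GSBD^2(\O)$ minimize $\int W(e(v))\,dx+\HH^1(J_v)$ under compactly supported perturbations, and let $K$ be the support of $\HH^1\res J_v$ in $\O$. Then $\HH^1(K\setminus J_v)=0$, and $(v,K)$ is an absolute minimizer in $\O$.
\end{itemize}

\step{Choice of the axes.} For $t\neq0$ let $P(t):=\CC^{-1}(t\otimes t):(t\otimes t)>0$, and consider the matrix
$$\mathbf B:=\frac12\int_{\partial B_1}\frac{t\otimes t}{P(t)}\,d\HH^1(t)=\int_\R\frac{t_s\otimes t_s}{P(t_s)}\,ds .$$
Up to a factor, this is the Barnett--Lothe matrix of dislocation theory. We choose orthonormal axes in which $\mathbf B$ is diagonal and $\mathbf B_{11}\leq\mathbf B_{22}$, and we set
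$$\kappa:=\frac{\mathbf B_{22}}{16},\qquad dm(s):=\frac{ds}{\mathbf B_{22}P(t_s)} .$$
Then $m$ is a probability measure on $\R$, and
\begin{equation}\label{eq:moments}
\int s\,dm=0,\qquad\int s^2\,dm\leq1 .
\end{equation}
In the isotropic case any choice of axes will do, and
$$dm(s)=\frac2\pi\,\frac{ds}{(1+s^2)^2},\qquad\kappa=\frac{\pi\mu(\lambda+\mu)}{8(\lambda+2\mu)} .$$

\section{A sharp lower bound on the elastic energy}\label{sec:bound}

\noindent Along a line which misses the crack, the integral of the longitudinal strain is prescribed by the rigid movements at infinity. In this section we turn this observation into a sharp inequality. There are three ingredients, and all three are equalities for the hinge.

\subsection{The ray transform}

If $f\in L^2(\R^2;\Ms)$ has compact support, its \emph{ray transform} is the family of functions
$$h_s(p):=\int_\R f(p+sy,y)\,t_s\cdot t_s\,dy .$$

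\begin{lem}\label{lem:ray}
One has $\displaystyle\int_{\R^2}W(f)\,dx\geq\frac{8\kappa}\pi\int_\R[h_s]^2\,dm(s)$.
\end{lem}

\begin{proof}
By Fubini's theorem, $\hat h_s(\eta)=\hat f(\eta,-s\eta)t_s\cdot t_s$. For a complex symmetric matrix $A$, the Cauchy--Schwarz inequality gives $|At\cdot t|^2\leq P(t)\,\CC A:\bar A$, with equality when $\CC A$ is a multiple of $t\otimes t$. Plancherel's formula and the change of variables $\xi=(\eta,-s\eta)$ then yield
\begin{equation}\label{eq:plancherel}
\int W(f)\,dx=\frac1{4\pi^2}\iint\big(\CC\hat f:\ol{\hat f}\big)(\eta,-s\eta)\,|\eta|\,d\eta\,ds\geq\frac1{2\pi}\int\frac{[h_s]^2}{P(t_s)}\,ds .\qedhere
\end{equation}
\end{proof}

\subsection{A one-dimensional inequality}

The test function in the next proof is modeled on the one used for the analytic capacity of linear sets \cite{AB,P}. The bound on its norm is a form of Littlewood's subordination principle and is contained in \cite{EW}. We prove it because we need the equality case.

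\begin{lem}\label{lem:1d}
Let $A\subset\R$ be open and $\omega\neq0$. If $[h]<\infty$ and $h(p)=\omega p$ a.e. in $A$, then
$$[h]^2\geq\frac\pi8\,\omega^2|A|^2 .$$
If equality holds, then $A$ is an interval up to a null set.
\end{lem}

\begin{proof}
Restricting \eqref{eq:seminorm} to $A\times A$ shows that $|A|=:2a$ is finite. We may assume that $a>0$. For $z$ in the complex half-plane $\Hp^+$, define
$$w_A(z):=\int_A\frac{dp}{z-p},\qquad\Psi_A:=\cosh(w_A/2)-1 .$$
For $A_0=(-a,a)$ we get $w_{A_0}=\log\frac{z+a}{z-a}$ and $\Psi_{A_0}=-\varphi'$, where
\begin{equation}\label{eq:phi}
\varphi(z):=z-\sqrt{z^2-a^2}
\end{equation}
and the root is equivalent to $z$ at infinity. The function $\varphi$ maps $\Hp^+$ conformally onto a half-disc of radius $a$. Hence $\int_{\Hp^+}|\Psi_{A_0}|^2=\pi a^2/2$.

\step{The norm of $\Psi_A$.} We claim that
\begin{equation}\label{eq:bergman}
\int_{\Hp^+}|\Psi_A|^2\leq\frac{\pi a^2}2,
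\end{equation}
with strict inequality unless $A$ is an interval up to a null set. Since $-\pi<\Im w_A<0$, the function $\zeta:=a\coth(w_A/2)$ maps $\Hp^+$ into itself. It satisfies $w_A=w_{A_0}\circ\zeta$, so that $\Psi_A=\Psi_{A_0}\circ\zeta$. Moreover $\zeta(iy)/(iy)\to1$ as $y\to\infty$, and the Herglotz representation gives $\Im\zeta(z)\geq\Im z$. If equality holds at one point, then $\zeta$ is a real translation. In that case $A$ is an interval up to a null set, and \eqref{eq:bergman} is an equality.

Otherwise, fix $y>0$. The function $\zeta_y(z):=\zeta(z+iy)-iy$ maps $\ol{\Hp^+}$ into $\Hp^+$. For $t\in\R$, the positive harmonic function $N(z):=\Im\frac1{t-\zeta_y(z)}$ dominates the Poisson integral of its boundary values, and $\sigma N(i\sigma)\to1$ as $\sigma\to\infty$. Therefore $\int_\R N(x)\,dx\leq\pi$. The function $F:=|\Psi_{A_0}(\cdot+iy)|^2$ is bounded and continuous on $\ol{\Hp^+}$, subharmonic, and not harmonic. It is thus strictly smaller in $\Hp^+$ than its Poisson integral, and
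$$\int_\R|\Psi_A(x+iy)|^2\,dx=\int_\R F(\zeta_y(x))\,dx<\frac1\pi\iint F(t)\Im\frac1{t-\zeta_y(x)}\,dt\,dx\leq\int_\R F(t)\,dt .$$
Integration with respect to $y$ proves the claim.

\step{Duality.} Let $U$ be the harmonic extension of $h$. We show that
\begin{equation}\label{eq:pairing}
\int_{\Hp^+}\nabla U\cdot(\Re\Psi_A,-\Im\Psi_A)=-\frac{\pi\omega a^2}2 .
\end{equation}
Suppose first that $A$ is a finite union of intervals. Then $\Psi_A$ is real on $\R\setminus\ol A$ and extends holomorphically to the complement of $\ol A$. Its singularities at the end points are at most of order $-1/2$, and $\Psi_A(z)=a^2/(2z^2)+O(|z|^{-3})$ at infinity. Expanding Cauchy's formula $\Psi_A(z)=\frac1\pi\int_A\frac{\Im\Psi_A(p)}{p-z}\,dp$ at infinity, we find
$$\int_A\Im\Psi_A\,dp=0,\qquad\int_Ap\,\Im\Psi_A\,dp=-\frac{\pi a^2}2 .$$
The field $(\Re\Psi_A,-\Im\Psi_A)$ is divergence free, so the left-hand side of \eqref{eq:pairing} equals $\int_Ah\Im\Psi_A\,dp$. This is Green's formula when $h\in\mathcal C_c^\infty(\R)$, and it extends by density because $\Im\Psi_A$ belongs to $L^{3/2}(A)$ and has zero mean. Hence \eqref{eq:pairing} holds.

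In general, let $A_n$ be finite unions of components of $A$ increasing to $A$. Then $\Psi_{A_n}\to\Psi_A$ pointwise, hence weakly in $L^2(\Hp^+)$ by \eqref{eq:bergman}, and \eqref{eq:pairing} passes to the limit. The lemma follows from \eqref{eq:bergman}, \eqref{eq:pairing} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A Crofton inequality}

For a Borel set $Z\subset\R^2$ of finite length, we define the \emph{defect}
$$\D(Z):=\HH^1(Z)-\int_\R|\pi_s(Z)|\,dm(s).$$

\begin{lem}\label{lem:crofton}
\begin{itemize}
\item[(i)] If $Z'\subset Z$, then $0\leq\D(Z')\leq\D(Z)$. If $\D(Z)=0$, then $Z$ is rectifiable and its tangent is horizontal almost everywhere. This remains true if $m$ is replaced by any absolutely continuous probability measure satisfying \eqref{eq:moments}.
\item[(ii)] Let $K$ have locally finite length and be the support of $\HH^1\res K$. If $\D(Z)=0$ for every compact $Z\subset K$, then $K$ is contained in a horizontal line.
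\end{itemize}
\end{lem}

\begin{proof}
Let $Z_r$ be the rectifiable part of $Z$, with unit tangent $\tau=(\tau_1,\tau_2)$. By Besicovitch's projection theorem (see \cite{Mat}) and the area formula,
\begin{equation}\label{eq:area}
|\pi_s(Z)|\leq\int_{Z_r}|\tau_1-s\tau_2|\,d\HH^1\quad\text{for a.e. }s .
\end{equation}
By \eqref{eq:moments}, $\int|\tau_1-s\tau_2|\,dm\leq(\int|\tau_1-s\tau_2|^2\,dm)^{1/2}\leq1$, and the first inequality is strict unless $\tau_2=0$. This proves that $\D\geq0$ and gives the equality case. Monotonicity follows from $\D(Z)\geq\D(Z')+\D(Z\setminus Z')$.

Under the assumption of (ii), each compact $Z\subset K$ satisfies $|\pi_s(Z)|\leq\HH^1(Z)$ for all $s$, with equality for almost every $s$. By \eqref{eq:usc}, equality holds for every $s$. Let $x$ and $y$ be two points at which $K$ has a horizontal approximate tangent line. If $x_2\neq y_2$, choose $s$ with $\pi_s(x)=\pi_s(y)$, and $\e>0$ with $\e|s|<1/2$. Let $Z$ be the part of $K$ in the two translates of $[-r,r]\times[-\e r,\e r]$ centered at $x$ and $y$. Then $\HH^1(Z)=4r+o(r)$ as $r\to0$, while $|\pi_s(Z)|\leq3r$, a contradiction. Thus almost all points of $K$ have the same height, and hence all of them do.
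\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:sharp}
Let $(v,L)$ be a pair in $\R^2$, let $\omega\in\R$, and set $w^\pm:=v\mp\frac\omega2x^\perp$ in $\Hp^\pm$.
\begin{itemize}
\item[(i)] Assume that $L\setminus B_r=\Lambda\setminus B_r$ and $\nabla w^\pm\in L^2(\Hp^\pm\setminus\ol{B_r})$ for some $r>0$. Then
\begin{equation}\label{eq:sharp}
\int_{\R^2}W(e(v))\,dx\geq\kappa\omega^2\Big(\int_\R|\R\setminus\pi_s(L)|\,dm(s)\Big)^2\geq\kappa\omega^2\big(2r-\HH^1(L\cap B_r)\big)_+^2 .
\end{equation}
\item[(ii)] Assume that $L\subset\Lambda$, $\nabla w^\pm\in L^2(\Hp^\pm)$ and $\omega\neq0$. Then $\int_{\R^2}W(e(v))\,dx\geq\kappa\omega^2|\Lambda\setminus L|^2$, and equality implies that $\Lambda\setminus L$ is an interval up to a null set.
\end{itemize}
\end{prop}

\begin{proof}
(i) By Lemma \ref{lem:cutoff} we may assume that $w^\pm$ vanish outside a large disc. Let $h_s$ be the ray transform of $e(v)$, and let $A_s:=\R\setminus\pi_s(L)$, which is an open subset of $(-r,r)$. For almost every $p\in A_s$, the function $y\mapsto v(p+sy,y)\cdot t_s$ is absolutely continuous, with derivative $e(v)t_s\cdot t_s$. It is equal to $\pm\omega p/2$ when $\pm y$ is large. Hence $h_s(p)=\omega p$ a.e. in $A_s$. Lemmas \ref{lem:ray} and \ref{lem:1d}, followed by Jensen's inequality, give the first inequality in \eqref{eq:sharp}. Since $|A_s|\geq2r-|\pi_s(L\cap B_r)|$, the second one follows from Lemma \ref{lem:crofton}.

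(ii) Let $(\tilde h,h)$ be the components of $w^--w^+$ on $\Lambda$. If $w^\pm$ have bounded support, the ray transform of the field equal to $e(w^\pm)$ in $\Hp^\pm$ is $h+s\tilde h$. Since $m$ has mean zero, Lemma \ref{lem:ray} shows that the elastic energy is at least $\frac{8\kappa}\pi[h]^2$. By Lemma \ref{lem:cutoff}, this remains true without the assumption on the supports. As $h(p)=\omega p$ on $\Lambda\setminus L$, we conclude by Lemma \ref{lem:1d}.
\end{proof}

\section{The hinge}\label{sec:hinge}

\noindent We now construct a pair for which \eqref{eq:sharp} is an equality, and we optimize the width of its ligament.

\begin{thm}\label{thm:hinge}
Let $\CC$ be any Hooke tensor, and choose the axes as in Section \ref{sec:mech}. For $\omega\neq0$ set
$$a:=\frac1{4\kappa\omega^2},\qquad K_\omega:=\Lambda\setminus(-a,a).$$
There is a displacement $u_\omega$ such that $(u_\omega,K_\omega)$ is an absolute minimizer in $\R^2$, and in particular a global minimizer. It satisfies
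\begin{equation}\label{eq:hinge}
\nabla\Big(u_\omega\mp\frac\omega2x^\perp\Big)\in L^2(\Hp^\pm),\qquad\int_{\R^2}W(e(u_\omega))\,dx=a,
\end{equation}
and its jump across $\Lambda$ is
\begin{equation}\label{eq:jump}
u_\omega^+-u_\omega^-=\omega\sgn(x_1)\sqrt{(x_1^2-a^2)_+}\;e_2 .
\end{equation}
\end{thm}

\begin{proof}
{\bf Construction.} Let $\varphi$ be given by \eqref{eq:phi}, and let
$$h(p):=\omega\Re\varphi(p)=\omega\Big(p-\sgn(p)\sqrt{(p^2-a^2)_+}\Big).$$
Then $h\in L^2(\R)$ and $[h]^2=\pi\omega^2a^2/2$. Define a real tensor field $f$ by
$$\hat f(\eta,-s\eta):=\hat h(\eta)\,\frac{\CC^{-1}(t_s\otimes t_s)}{P(t_s)} .$$
The computation \eqref{eq:plancherel} shows that $f\in L^2$ and
$$\int_{\R^2}W(f)\,dx=\frac{8\kappa}\pi[h]^2=4\kappa\omega^2a^2=a .$$
Consider the measure $g:=f\,dx-h\,e_2\otimes e_2\,\HH^1\res\Lambda$. Since $(\eta,-s\eta)^\perp=\eta t_s$, its Fourier transform satisfies $\hat g(\xi)\xi^\perp\cdot\xi^\perp=0$, and also $|\hat g(\xi)|\leq C|\hat h(\xi_1)|$. Therefore $\hat g(\xi)$ is the symmetric part of $i\hat w(\xi)\otimes\xi$ for a unique vector $\hat w(\xi)$, and $|\hat w(\xi)|\leq C|\hat h(\xi_1)|/|\xi|$. This defines a real tempered distribution $w$ whose symmetrized gradient is $g$. Since $g$ is a measure, $w$ is locally integrable. Moreover $\int\xi_1^2|\hat w|^2\,d\xi\leq C[h]^2$, so that $\partial_1w\in L^2(\R^2)$. As $e(w)=f$ outside $\Lambda$, it follows that $\nabla w\in L^2(\Hp^\pm)$. The singular part of $g$ shows that $w^+-w^-=-he_2$ on $\Lambda$.

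We set $u_\omega:=w\pm\frac\omega2x^\perp$ in $\Hp^\pm$. Then \eqref{eq:hinge} and \eqref{eq:jump} hold. The jump vanishes on $(-a,a)$, so $(u_\omega,K_\omega)$ is a pair.

\step{Minimality.} Let $(v,L)$ be a competitor in a disc. We may enlarge this disc to $B_r$ with $r>a$. Set $\delta:=2r-\HH^1(L\cap B_r)$. By Proposition \ref{prop:sharp},
$$\int_{\R^2}W(e(v))\,dx\geq\frac{\delta_+^2}{4a}\geq\delta-a .$$
Consequently
$$\int_{\R^2}W(e(v))\,dx+\HH^1(L\cap B_r)\geq2r-a=\int_{\R^2}W(e(u_\omega))\,dx+\HH^1(K_\omega\cap B_r).$$
The elastic energies outside $B_r$ are finite and equal, and the result follows.
\end{proof}

\begin{rem}\label{rem:explicit}
In the isotropic case, let $\vartheta=\frac{\lambda+\mu}{\lambda+2\mu}$ and $F(z)=\sqrt{z^2-a^2}$, with $z=x_1+ix_2$. Up to a rigid movement,
$$u_\omega=\frac\omega2\begin{pmatrix}-(1-\vartheta)\Im F-\vartheta x_2\Re F'\\ \Re F+\vartheta x_2\Im F'\end{pmatrix}\quad\text{in }\Hp^+,$$
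the first component being even in $x_2$ and the second one odd. Indeed this field has the jump \eqref{eq:jump}, and its stress is square integrable and divergence free in $\R^2$, as is $\CC f$. It is the classical solution for a tilted flat punch (see \cite{Mu}). What is new is its minimality among all cracks.
\end{rem}

Placing a tip at the origin and taking $\omega$ large, we find that the $\e$-regularity statement (c) of the introduction fails.

\begin{cor}
For every Hooke tensor and every $\e>0$, there is an absolute minimizer $(u,K)$ in $B_1$ with the following properties. The crack contains $0$ and lies within Hausdorff distance $\e$ of a diameter, $\int_{B_1}W(e(u))\,dx<\e$, and $0$ is a crack tip.
\end{cor}

\begin{rem}
Theorem \ref{thm:hinge} says in particular that no crack increment, whatever its size and shape, releases more energy than its length. Since $K_\omega$ increases with $\omega>0$, the family $(u_\omega,K_\omega)$ is an irreversible evolution made of absolute minimizers. The crack grows continuously along a straight path which has not been prescribed, and the ligament never breaks.
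\end{rem}

\section{Global minimizers which are flat at infinity}\label{sec:flat}

\noindent From now on $\CC$ is isotropic. We call \emph{hinge} any pair obtained from some $(u_\omega,K_\omega)$ by a rotation, a translation, and the addition of a rigid movement. In this section we prove that lines and hinges are the only global minimizers whose blow-downs are lines. The energy gained by a hinge is bounded, so we need to cut and paste at large scales with errors tending to zero. We first set up a tool for this.

\subsection{Windows}

Let $(u,K)$ be a global minimizer. A \emph{window} is an open square $Q$, equal to $(-\ell,\ell)^2$ in some direct orthonormal coordinates $y$, such that
$$(\pm\ell,0)\in K,\qquad K\cap\ol Q\subset Z_Q:=\big\{|y_2|\leq\min\big(\ell/4,\,100(\ell-|y_1|)\big)\big\}.$$
The points $(\pm\ell,0)$ are its \emph{ends}, and the segment joining them is its \emph{chord}. We set $Q^\pm:=Q\cap\{\pm y_2>0\}$, and define the \emph{collars} $U^\pm:=Q^\pm\setminus(Z_Q\cup\{|y|\leq\ell/2\})$. These are Lipschitz domains of fixed shape which do not meet $K$, and $\partial U^\pm$ contains $\partial Q\cap\{\pm y_2\geq0\}$. Let $\rho^\pm$ be associated to $u$ in $U^\pm$, and let $\omega_Q$ be the difference of their rotations. We set
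$$\e_Q:=\int_{U^+\cup U^-}W(e(u))\,dx,\qquad\delta_Q:=2\ell-\HH^1(K\cap Q),$$
and we denote by $\D_Q$ the defect of $K\cap Q$ in the coordinates $y$. The functions $u-\rho^\pm$ extend from $U^\pm$ to compactly supported $z^\pm\in H^1(\R^2;\R^2)$ with
\begin{equation}\label{eq:ext}
\int_{\R^2}|\nabla z^\pm|^2+\ell^{-2}|z^\pm|^2\,dx\leq C\e_Q .
\end{equation}

\begin{lem}\label{lem:window}
Let $Q$ be a window.
\begin{itemize}
\item[(i)] If $v\in H^1(Q^+\cup Q^-;\R^2)$ and $v=u$ on $\partial Q$, then $\E(u,K;Q)\leq2\ell+\int_QW(e(v))\,dx$. In particular $\delta_Q\geq-C\e_Q$.
\item[(ii)] $\kappa\omega_Q^2(\delta_Q+\D_Q)_+^2\leq\int_QW(e(u))\,dx+C\e_Q$.
\item[(iii)] If $U^+$ and $U^-$ lie in different components of $\R^2\setminus K$, then $\delta_Q\leq0$. If they lie in the same component, then every pair equal to $(u,K)$ outside $Q$ is a topological competitor in any disc containing $\ol Q$.
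\end{itemize}
\end{lem}

\begin{proof}
The set $\partial Q\setminus K$ consists of two arcs, which border $U^+$ and $U^-$. Replace $K\cap Q$ by the chord. A path avoiding the new crack enters and leaves $Q$ through the same arc, so it can be rerouted along that arc so as to avoid $K$. This competitor is thus topological, which proves the first part of (i). For the second part, take $v=\rho^\pm+z^\pm$ in $Q^\pm$. The same rerouting proves the second part of (iii).

Now work in the coordinates $y$. Let $L:=(K\cap Q)\cup(\Lambda\setminus Q)$, and let $v:=u$ in $Q$ and $v:=\rho^\pm+z^\pm$ in $\Hp^\pm\setminus Q$. Then
$$\int|\R\setminus\pi_s(L)|\,dm\geq2\ell-\int|\pi_s(K\cap Q)|\,dm=\delta_Q+\D_Q .$$
Applying Proposition \ref{prop:sharp} (i) to $v-(\rho^++\rho^-)/2$ gives (ii). Finally, a line $\{\pi_s=p\}$ which misses $L$ joins the two arcs without meeting $K$. If they lie in different components there is no such line, and $\delta_Q\leq0$.
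\end{proof}

Windows exist wherever the crack is flat. Suppose that $K/r_n$ converges to a line, and let $y\neq y'$ be two points of that line. By Lemma \ref{lem:cone}, for large $n$ there is a window with ends $r_n(y+o(1))$ and $r_n(y'+o(1))$.

\subsection{Rigidity}

\begin{thm}\label{thm:flat}
Let $\CC$ be isotropic, and let $(u,K)$ be a global minimizer such that every blow-down of $K$ is a line. Then either $K$ is a line and $u$ is a rigid movement on each side of it, or $(u,K)$ is a hinge.
\end{thm}

\begin{proof}
We first define the relative rotation at infinity and prove that the elastic energy is finite. We then show that the crack is straight enough at infinity for a hinge to be glued in. This forces equality in Proposition \ref{prop:sharp}.

We may assume that $0\in K$. Let $E(r):=\int_{B_r}W(e(u))\,dx$. By (P1) and Lemma \ref{lem:liouville}, $E(r)=o(r)$ as $r\to\infty$.

\step{Step 1: The rotation at infinity.} For large $k\in\mathbb N$, choose unit vectors $\theta_k$ such that $2^{-k}K$ is asymptotically close to $\R\theta_k$, and $\theta_{k+1}-\theta_k\to0$. The discs $D_k^\pm$ with center $\pm2^k\theta_k^\perp$ and radius $\frac342^k$ do not meet $K$, and $D^\pm_k$ overlaps $D^\pm_{k+1}$. Hence all the $D_k^+$ lie in one component $O^+$ of $\R^2\setminus K$, and all the $D_k^-$ in one component $O^-$. Let $b_k^\pm+\alpha_k^\pm x^\perp$ be associated to $u$ in $D_k^\pm$. With $E_k:=E(2^{k+3})-E(2^{k-3})$, we have
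\begin{equation}\label{eq:chain}
2^k|\alpha^\pm_{k+1}-\alpha^\pm_k|+|b^\pm_{k+1}-b^\pm_k|\leq C\sqrt{E_k}.
\end{equation}
Since $E_k=o(2^k)$, the rotations $\alpha_k^\pm$ converge to some $\alpha^\pm$, and
\begin{equation}\label{eq:small}
2^k|\alpha_k^\pm-\alpha^\pm|+|b_k^\pm|=o(2^{k/2}).
\end{equation}
Subtracting a rigid movement from $u$, we assume that $\alpha^\pm=\pm\omega/2$ for some $\omega\in\R$.

By Lemma \ref{lem:cone} there are points $x_k^\pm=\pm2^k\theta_k+o(2^k)$ of $K$ such that
\begin{equation}\label{eq:conepts}
|(x-x_k^\pm)\cdot\theta_k^\perp|\leq60\,|(x-x_k^\pm)\cdot\theta_k|\quad\text{for all }x\in K\cap B_{2^{k+4}} .
\end{equation}
Let $Q_k$ be the window with ends $x_k^-$ and $x_k^+$, and let $2\ell_k$ be its side.

We claim that $\omega\neq0$ if $O^+=O^-$. Otherwise, by \eqref{eq:small}, the rigid movements $\rho^\pm$ of $Q_k$ satisfy $|\rho^+-\rho^-|=o(\sqrt{\ell_k})$ in $Q_k$. In the coordinates of $Q_k$, let $\chi$ be a cut-off function equal to $1$ for $|y|\leq\ell_k/4$ and to $0$ for $|y|\geq\ell_k/2$. The function equal to $\chi\rho^++(1-\chi)(\rho^\pm+z^\pm)$ in $Q_k^\pm$ has elastic energy $o(\ell_k)$, and it only jumps on a part of the chord of length $3\ell_k/2$. It is admissible by Lemma \ref{lem:window} (iii). This contradicts minimality, since $\HH^1(K\cap Q_k)=2\ell_k+o(\ell_k)$ by (P1).

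Consider now any sequence of windows with ends $r_n(y+o(1))$ and $r_n(y'+o(1))$, where $r_n\to\infty$ and $y\neq y'$. Their collars are joined to the discs $D_k^\pm$ of comparable size by Lipschitz domains of fixed shape which miss $K$. Hence $|\omega_Q|\to|\omega|$. By Lemma \ref{lem:window}, these windows eventually satisfy
\begin{equation}\label{eq:deficit}
\delta_Q\leq C_0\Big(\int_QW(e(u))\,dx\Big)^{1/2},
\end{equation}
where $C_0=C/|\omega|$ if $O^+=O^-$, and $C_0=0$ if $O^+\neq O^-$.

\step{Step 2: The elastic energy is finite.} We show that $E$ is bounded if $O^+=O^-$, and that $E\equiv0$ if $O^+\neq O^-$. Suppose the contrary. Let $r_n$ maximize $r^{-3/2}E(r)$ on $[n,\infty)$, and let $\lambda_n:=E(r_n)>0$. In both cases $C_0\sqrt{\lambda_n}=o(\lambda_n)$. Up to a subsequence and a rotation, $K/r_n\to\Lambda$. The functions $v_n:=\lambda_n^{-1/2}u(r_n\cdot)$ have elastic energy $1$ in $B_1$, and at most $r^{3/2}$ in $B_r$ for $r\geq1$. We may thus assume that $W(e(v_n))\,dx\wto\nu$, where
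$$\nu(\ol{B_1})\geq1,\qquad\nu(B_r)\leq r^{3/2}\quad\text{for }r\geq1 .$$
By interior regularity, we may also assume that $e(v_n)\to e(v)$ locally uniformly in $\Hp^\pm$, for some $v$. Then $\nu=W(e(v))\,dx$ outside $\Lambda$.

Let $Q=(-\ell,\ell)^2$ with $\nu(\partial Q)=0$. There are windows for $K$ whose images under $x\mapsto x/r_n$ converge to $Q$. Transforming $v_n$ by similarities which tend to the identity changes neither $\nu$ nor $e(v)$, so we may assume that these images are equal to $Q$. The closures of the collars $U^\pm$ of $Q$ meet $\Lambda$ only at two points, which carry no mass. Therefore $e(v_n)\to e(v)$ in $L^2(U^\pm)$. By Korn's inequality there are rigid movements $\rho_n^\pm$ such that $v_n-\rho_n^\pm-v\to0$ in $H^1(U^\pm)$. Extend these differences to functions $z_n^\pm\to0$ in $H^1(Q^\pm)$.

Let $\phi\in H^1(Q^+\cup Q^-;\R^2)$ vanish on $\partial Q$. We scale back the function $\rho_n^\pm+v+\phi+z_n^\pm$ and use it in Lemma \ref{lem:window} (i). Together with \eqref{eq:deficit}, this gives
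$$\lambda_n\int_QW(e(v_n))\,dx\leq\lambda_n\Big(\int_QW(e(v+\phi))\,dx+o(1)\Big)+C_\ell\,C_0\sqrt{\lambda_n}.$$
Hence $\nu(Q)\leq\int_QW(e(v+\phi))\,dx$, for arbitrarily large $\ell$. The choice $\phi=0$ shows that $\nu(\Lambda)=0$. It follows that $v$ solves the system of elasticity with zero traction in both half-planes. By Lemma \ref{lem:liouville}, $\nu=0$, a contradiction.

If $O^+\neq O^-$, we conclude from (P2) that $K$ is a line, and $u$ is rigid on each side. From now on $O^+=O^-$. Thus $\omega\neq0$ and $E_\infty:=\int_{\R^2}W(e(u))\,dx<\infty$. We set $a:=1/(4\kappa\omega^2)$.

\step{Step 3: The two ends of the crack are straight.} By \eqref{eq:conepts}, for large $k$ any two of the points $x_k^+$, $x_{k+1}^+$, $x_{k+2}^+$ are the ends of a window. Also by \eqref{eq:conepts}, the part of $K$ in the largest of these three windows is the disjoint union of $\{x^+_{k+1}\}$ and of its parts in the other two. The elastic energy in these windows tends to $0$. By Lemma \ref{lem:window} (i) and \eqref{eq:deficit}, so does $\delta_Q$ for each of them. Therefore
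$$|x^+_{k+1}-x^+_k|+|x^+_{k+2}-x^+_{k+1}|-|x^+_{k+2}-x^+_k|\to0 .$$
This means that the angle between two consecutive chords is $o(2^{-k/2})$. The directions of the chords thus converge, with error $o(2^{-k/2})$. So $\theta_k$ converges as well, and we choose the axes so that $\theta_k\to e_1$. Summing over the chords, and arguing in the same way with $x_k^-$, we get
\begin{equation}\label{eq:height}
{\rm dist}(x_k^\pm,\Lambda)=o(2^{k/2}).
\end{equation}

\step{Step 4: Comparison with the hinge.} Since $\sum_kE_k<\infty$, estimate \eqref{eq:chain} and the Cauchy--Schwarz inequality give
$$2^k|\alpha_k^\pm\mp\omega/2|\to0,\qquad|b_k^\pm|=o(\sqrt k).$$
Let $R_k:=2^{k-3}$. By \eqref{eq:ext}, the functions $u\mp\frac\omega2x^\perp-b_k^\pm$ extend from the collars of $Q_k$ to functions $z_k^\pm\in H^1(Q_k;\R^2)$ which vanish in $B_{R_k}$ and satisfy $\|\nabla z_k^\pm\|_{L^2}\to0$. By Lemma \ref{lem:cutoff}, there are functions $w_k^\pm$ on $\Hp^\pm$, supported in $B_{R_k}$ and equal to $u_\omega\mp\frac\omega2x^\perp$ in $B_{2a}$, such that $e(w_k^\pm)\to e(u_\omega)$ in $L^2(\Hp^\pm)$. Finally, let $\chi_k$ be a logarithmic cut-off, equal to $1$ in $B_{2a}$ and to $0$ outside $B_{R_k}$, with $\int|\nabla\chi_k|^2\,dx\leq C/k$.

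The broken line through $x_k^-$, $-R_ke_1$, $R_ke_1$ and $x_k^+$ has length $2\ell_k+o(1)$, by \eqref{eq:height}. It divides $Q_k$ into an upper and a lower part, on which we define
$$v_k:=\pm\frac\omega2x^\perp+w_k^\pm+(1-\chi_k)b_k^\pm+z_k^\pm .$$
Then $v_k=u$ on $\partial Q_k$, and $v_k$ does not jump across $(-a,a)$. Its elastic energy tends to $a$, because $|b_k^\pm|^2/k\to0$. By Lemma \ref{lem:window} (iii) and minimality, $\E(u,K;Q_k)\leq2\ell_k-a+o(1)$. In other words,
\begin{equation}\label{eq:gain}
\delta_{Q_k}\geq E_\infty+a-o(1).
\end{equation}

\step{Conclusion.} Since $\e_{Q_k}\to0$ and $\kappa\omega_{Q_k}^2\to1/(4a)$, Lemma \ref{lem:window} (ii) gives
$$\delta_{Q_k}+\D_{Q_k}\leq2\sqrt{aE_\infty}+o(1).$$
Comparing with \eqref{eq:gain}, we obtain $E_\infty=a$, $\D_{Q_k}\to0$ and $\delta_{Q_k}\to2a$. Let $Z\subset K$ be compact. By Lemma \ref{lem:crofton} (i), its defect in the axes of $Q_k$ tends to $0$. The directions of these axes converge to $e_1$ and $e_2$, so \eqref{eq:usc} and Fatou's lemma give $\D(Z)=0$. By Lemma \ref{lem:crofton} (ii), $K\subset\Lambda$, and then $|\Lambda\setminus K|=\lim\delta_{Q_k}=2a$.

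Korn's inequality in half-planes and Step 1 show that $\nabla(u\mp\frac\omega2x^\perp)\in L^2(\Hp^\pm)$. Since $E_\infty=a=\kappa\omega^2(2a)^2$, equality holds in Proposition \ref{prop:sharp} (ii). As $K$ is the support of $\HH^1\res K$, we get $K=K_\omega$ after a translation. Finally, both $u$ and $u_\omega$ satisfy the weak equilibrium equations in $\R^2\setminus K_\omega$, and by Lemma \ref{lem:cutoff} these can be tested with $u-u_\omega$. Hence $e(u-u_\omega)=0$, and $u-u_\omega$ is a rigid movement.
\end{proof}

\section{A stressed minimizer which disconnects the plane}\label{sec:sep}

\noindent Our second example comes from the following observation. Cut out of the hinge a sector of angle $2\pi/3$ whose vertex is a tip and whose bisector is the corresponding half-line. The crack becomes a propeller with a gap of length $2a$, while the elastic energy becomes strictly smaller than $a$. This pair is not claimed to be minimal, but it shows that a ligament gains more near a triple junction than far from it. Theorem \ref{thm:flat} allows us to deduce that the optimal ligament stays at a bounded distance from the junction.

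\begin{thm}\label{thm:sep}
Let $\CC$ be isotropic. There is a global minimizer $(u,K)$ such that $\R^2\setminus K$ is disconnected,
$$0<\int_{\R^2}W(e(u))\,dx<\infty,$$
and $K/r\to Y$ as $r\to\infty$.
\end{thm}

\begin{proof}
Fix $\omega>0$ and $a=1/(4\kappa\omega^2)$. Let $S_+\ni e_2$, $S_-\ni-e_2$ and $S_0\ni-e_1$ be the components of $\R^2\setminus Y$. Below, $R$ tends to infinity along a sequence, from which we freely extract subsequences. Constants do not depend on $R$.

\step{A Dirichlet problem.} For $T>0$, let $\psi_T:=\pm\frac\omega2x^\perp$ in $S_\pm$ and $\psi_T:=Te_1$ in $S_0$. By Section \ref{sec:gsbd}, there is a minimizer $v_T$ of
$$\int_{B_R}W(e(v))\,dx+\HH^1(J_v\cap\ol{B_R})$$
among all $v\in GSBD^2(B_{2R})$ equal to $\psi_T$ outside $B_R$. By (P3) it defines an absolute minimizer in $B_R$. We compare it with the function equal to $Te_1$ in $S_0$, and in $S_+\cup S_-$ to $u_\omega(\cdot-ae_1)$, modified far away by Lemma \ref{lem:cutoff}. This shows that the minimum is at most $3R-a-\gamma+o(1)$ as $R\to\infty$, uniformly in $T$, where
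$$\gamma:=\int_{S_0}W\big(e(u_\omega)(x-ae_1)\big)\,dx .$$
We have $\gamma>0$, because $e(u_\omega)$ is analytic in $\Hp^\pm$ and not identically zero.

Let $T\to\infty$, with $R$ fixed. Along a subsequence, (P1) gives a topological minimizer $(u_R,K_R)$ in $B_R$, and Section \ref{sec:gsbd} gives a limit $v$ and a set $F$, which coincides with $S_0$ in $B_{2R}\setminus B_R$. In a component of $B_R\setminus K_R$, the functions $v_T$ converge after subtraction of rigid movements. If this component is not almost entirely contained in $F$, these rigid movements converge. The component is then disjoint from $F$, and we normalize $u_R$ by $u_R=v$ on it. In particular $(J_v\cup\partial^*F)\cap B_R\subset K_R$. Set
$$\Sigma:=K_R\cup\big((J_v\cup\partial^*F)\cap\partial B_R\big),\qquad\delta_R:=3R-\HH^1(\Sigma),\qquad E_R:=\int_{B_R}W(e(u_R))\,dx .$$
We apply (P1) in $B_{R-\eta}$ and \eqref{eq:CC} in $B_{R+\eta}\setminus\ol{B_{R-\eta}}$, and let $\eta\to0$. This yields
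\begin{equation}\label{eq:upper}
\delta_R\geq E_R+a+\gamma-o(1).
\end{equation}

\step{Bounds on the energy and on the crack.} Up to a null set, the reduced boundary of $F$ in $\R^2$ is a countable union of rectifiable Jordan curves \cite{ACMM}. Outside $\ol{B_R}$ it is a single arc from $R\tau_+$ to $R\tau_-$. The Jordan curve which contains this arc provides a simple arc $\Gamma\subset\ol{B_R}$ from $R\tau_+$ to $R\tau_-$ with $\HH^1(\Gamma\setminus\Sigma)=0$. Since $K_R$ is relatively closed, $\Gamma\cap B_R\subset K_R$.

Let $q=q_R$ maximize $x_1$ on $\Gamma$. It splits $\Gamma$ into two arcs $\Gamma_\pm$, from $q$ to $R\tau_\pm$. Since $\tau_++\tau_-=-e_1$,
$$X:=\HH^1(\Gamma)-2R-q_1=\sum_\pm\big(\HH^1(\Gamma_\pm)-(R\tau_\pm-q)\cdot\tau_\pm\big)\geq0,$$
and
\begin{equation}\label{eq:parabola}
|y|-y\cdot\tau_\pm\leq X\quad\text{for all }y\in\Gamma_\pm-q .
\end{equation}
From now on $|s|\leq1/16$. For $y\in\Gamma_\pm-q$ we have $y_1\leq0$. Since $1-\sqrt3/2>1/8$, it follows that
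$$\pi_s(y)\leq y_1+\frac{|y|}{16}\leq\frac12\Big(\frac{y_1}2+\frac{|y|}8\Big)\leq\frac12(|y|-y\cdot\tau_\pm)\leq\frac X2 .$$
Hence the lines $\{\pi_s=p\}$ with $p\in I_s:=(\pi_s(q)+X/2,R)$ miss $\Gamma$. They have $R\tau_\pm$ on their left and $Re_1$ on their right, so their two parts outside $B_R$ lie in $S_-$ and $S_+$. Let $G_s:=I_s\setminus\pi_s(\Sigma)$, and let $h_s$ be the ray transform of $e(u_R)$, extended by $0$ outside $B_R$. By slicing, for almost every $p\in G_s$ the line $\{\pi_s=p\}$ stays outside $F$, and $h_s(p)=\omega p$.

Let $m_0$ be the uniform probability measure on $(-\frac1{16},\frac1{16})$, and let $\D_0$ be the corresponding defect. Restricting \eqref{eq:seminorm} to $G_s\times G_s$ and using Lemma \ref{lem:ray}, we get
\begin{equation}\label{eq:Gs}
\omega^2\int|G_s|^2\,dm_0\leq2\pi\int[h_s]^2\,dm_0\leq CE_R .
\end{equation}
On the other hand $\pi_s(\Sigma\setminus\Gamma)\supset I_s\setminus G_s$, so that
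\begin{equation}\label{eq:proj}
|\pi_s(\Sigma\setminus\Gamma)|\geq R-\pi_s(q)-X/2-|G_s| .
\end{equation}
Averaging in $s$ and adding $\HH^1(\Gamma)$, we obtain
$$\delta_R+\frac X2+\D_0(\Sigma\setminus\Gamma)\leq\int|G_s|\,dm_0\leq C\sqrt{E_R}.$$
In view of \eqref{eq:upper}, we conclude that
\begin{equation}\label{eq:bounds}
E_R+X+\D_0(\Sigma\setminus\Gamma)\leq C .
\end{equation}
Applied to $y=R\tau_\pm-q$, estimate \eqref{eq:parabola} now gives $|q_R|\leq C\sqrt R$.

\step{Location of the holes.} Since $|\tau_1-s\tau_2|+|\tau_1+s\tau_2|\leq2$ for a unit vector $\tau$, inequality \eqref{eq:area} gives $|\pi_s(\Sigma\setminus\Gamma)|+|\pi_{-s}(\Sigma\setminus\Gamma)|\leq2\HH^1(\Sigma\setminus\Gamma)$ for almost every $s$. By \eqref{eq:proj}, this implies $|G_s|+|G_{-s}|\geq2\delta_R$. Using \eqref{eq:Gs}, we can therefore fix a slope $s=s_R$ such that $G:=G_s$ and $h:=h_s$ satisfy
$$|G|\geq\delta_R,\qquad[h]\leq C .$$
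Let $I$ be an interval of length $d$. The points of $I$ where $|\omega p-h_I|\leq\omega d/4$ lie in a subinterval of length $d/2$. By \eqref{eq:poincare} and Chebyshev's inequality, the rest of $G\cap I$ has measure at most $C/d$. Starting from $I=(-R,R)$ and iterating, we find a point $p_R$ such that
\begin{equation}\label{eq:tight}
|G\cap(p_R-d,p_R+d)|\geq\delta_R-C/d\quad\text{for all }d>0 .
\end{equation}
As $h$ vanishes outside $(-2R,2R)$, \eqref{eq:poincare} also gives $\int h^2\,dp\leq CR$. Since $\delta_R\geq a$ for large $R$, it follows from \eqref{eq:tight} that $|p_R|\leq C\sqrt R$. Moreover $G\subset I_s$, so that
$$-C\leq\Delta_R:=p_R-\pi_s(q_R)\leq C\sqrt R .$$

\step{The crack at large scales.} Let $d_R\to\infty$. We claim the following.
\begin{itemize}
\item[(A)] If $d_R\leq R$, then $(K_R-q_R)/d_R\to Y$ locally in the limit of the rescaled discs.
\item[(B)] If $c_R\in K_R$, $|c_R|=o(R)$ and $(c_R-q_R)\cdot e_1/d_R\to+\infty$, then $(K_R-c_R)/d_R\to\Lambda$.
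\end{itemize}
Since $E_R$ is bounded, every limit $K^*$ is a minimal set, by (P1) and (P2). In case (A), $K^*$ contains the parts of $\R_+\tau_+$ and $\R_+\tau_-$ which lie in its domain, by \eqref{eq:parabola}. If $d_R=o(R)$, the domain is $\R^2$, and $K^*=Y$ by (P2). Otherwise it suffices to treat $d_R=R$. Then the blow-ups of $K^*$ at $0$ are equal to $Y$, for the same reason, while $\HH^1(K^*\cap B_1)\leq3$. By monotonicity $K^*$ is a cone, so that $K^*=Y\cap B_1$.

In case (B), the discs $\ol{B_{rd_R}(c_R)}$ eventually miss $\Gamma$, for each fixed $r$. By \eqref{eq:bounds}, \eqref{eq:usc} and the convergence of lengths, $\D_0(K^*\cap\ol{B_r})=0$. Since $K^*$ is a line or a propeller and contains $0$, Lemma \ref{lem:crofton} (i) shows that $K^*=\Lambda$.

We next choose $c_R\in K_R$ such that
\begin{equation}\label{eq:center}
|\pi_s(c_R)-p_R|\leq C .
\end{equation}
If $\Delta_R$ is bounded, we take $c_R=q_R$. Otherwise we may assume that $\Delta_R\to\infty$. Let $y_R:=q_R+\Delta_Re_1$, and let $c_R$ minimize
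$$y\mapsto|\pi_s(y)-p_R|+\tfrac12|y-y_R|$$
on $K_R$. By (A) the minimum is $o(\Delta_R)$, so that $c_R=y_R+o(\Delta_R)$. Suppose that $d_R:=|\pi_s(c_R)-p_R|\to\infty$. By (B), there would be points of $K_R$ within $o(d_R)$ of each of the points $c_R\pm d_Re_1$, and one of them would contradict the choice of $c_R$. This proves \eqref{eq:center}.

\step{The rotations above and below $c_R$.} There is $M>0$ such that, for large $R$,
$$(K_R-c_R)\cap\{y:|y_2|\geq2|y_1|,\ M\leq|y|\leq R/2\}=\emptyset .$$
Otherwise this set would contain points with $d_R:=|y|\to\infty$. By (A) and (B), the sets $(K_R-c_R)/d_R$ would converge along a subsequence to $\Lambda$, or to $Y-\beta e_1$ with $\beta\geq0$. None of these contains a unit vector with $|y_2|\geq2|y_1|$.

The discs $D_r^\pm:=B_{r/3}(c_R\pm re_2)$, with $2M\leq r\leq R/3$, lie well inside this crack-free region. Let $\alpha^\pm_R(r)$ be the rotation of the rigid movement associated to $u_R$ in $D_r^\pm$. We claim that
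\begin{equation}\label{eq:rot}
|\alpha_R^\pm(r)\mp\omega/2|\leq C/r .
\end{equation}
By Section \ref{sec:korn} and the summation of a geometric series, it is enough to treat $r=R/3$. Since $\HH^1(\Sigma)\leq3R$, (A) and the convergence of lengths show that the part of $\Sigma$ in $\{|x_1|<R/50,\ |x_2|>R/5\}$ has length $o(R)$. Consider the square with center $\pm\frac R3e_2$ and side $R/25$, which lies in $D^\pm_{R/3}$. For all its points $x$ except a proportion $o(1)$, the half-line $x\pm\R_+e_2$ misses $\Sigma$, and slicing gives
$$\Big|u_R(x)\cdot e_2\mp\frac\omega2x_1\Big|\leq\int|e(u_R)|(x_1,y)\,dy .$$
The right-hand side has bounded mean square on the square, and so has the difference between $u_R$ and its associated rigid movement. This proves \eqref{eq:rot}.

\step{Passage to the limit.} By (P1), the translates $(u_R(c_R+\cdot),K_R-c_R)$ converge to a global minimizer $(u,K)$, with $0\in K$ and
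\begin{equation}\label{eq:fatou}
\int_{\R^2}W(e(u))\,dx\leq\liminf_{R\to\infty}E_R<\infty .
\end{equation}
In the components of $\R^2\setminus K$ which contain the discs $B_{r/3}(\pm re_2)$, estimate \eqref{eq:rot} allows us to take the rigid movements in (P1) to be constant. Then $u$ satisfies \eqref{eq:rot} in these discs for all $r\geq2M$. We may also assume that $s_R$, $\delta_R$ and $p_R-\pi_{s_R}(c_R)$ converge.

Fix $d>0$ and then a large $H$. For $p$ in the interval $(p_R-d,p_R+d)-\pi_s(c_R)$, let $x(y):=c_R+pe_1+yt_s$. By \eqref{eq:center}, $x(\pm H)\in D_H^\pm$. Define
$$g_R(p):=\big(u_R(x(H))-u_R(x(-H))\big)\cdot t_s-\int_{-H}^He(u_R)(x(y))\,t_s\cdot t_s\,dy .$$
Then $g_R=0$ on $G-\pi_s(c_R)$, because the corresponding lines miss $K_R$. By (P1), and up to additive constants, $g_R$ converges in $L^2$ to the function $g$ defined in the same way from $u$. Hence, by \eqref{eq:tight},
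\begin{equation}\label{eq:level}
\lim_{R\to\infty}\delta_R\leq\sup_{c\in\R}|\{g=c\}|+\frac Cd .
\end{equation}
If $e(u)$ were zero, \eqref{eq:rot} would give $g(p)=\omega p+\text{constant}$. Letting $d\to\infty$ in \eqref{eq:level} would then contradict \eqref{eq:upper}. So the elastic energy of $u$ is positive.

Suppose that $\Delta_R\to\infty$. By (B) and a diagonal argument, every blow-down of $K$ is $\Lambda$. By Theorem \ref{thm:flat}, $(u,K)$ is a hinge with horizontal crack, and by \eqref{eq:rot} its relative rotation is $\omega$. Its elastic energy is therefore $a$, and $g$ is a translate of the second component of \eqref{eq:jump}. The level sets of $g$ have measure at most $2a$, so \eqref{eq:level} gives $\lim\delta_R\leq2a$. But \eqref{eq:upper} and \eqref{eq:fatou} give $\lim\delta_R\geq2a+\gamma$, a contradiction.

\step{Conclusion.} Thus $\Delta_R$ is bounded and $c_R=q_R$. By (A) and a diagonal argument, $K/r\to Y$. It remains to show that $K$ disconnects the plane. By \eqref{eq:parabola} and \eqref{eq:bounds}, there are two points $z^\pm\notin K$ such that the half-lines $z^\pm\pm\R_+e_1$ miss $\Gamma-q_R$ for every $R$. Suppose that a path joins $z^-$ to $z^+$ in $\R^2\setminus K$. For large $R$ it misses $\Gamma-q_R$. Adding the two half-lines and translating by $q_R$, we get a path in $\ol{B_R}\setminus\Gamma$ which joins a boundary point near $-Re_1$ to a boundary point near $Re_1$. This is impossible, since $\Gamma$ joins $R\tau_+$ to $R\tau_-$ in $\ol{B_R}$.
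\end{proof}

\begin{rem}
By \cite{LLN}, the crack of Theorem \ref{thm:sep} is not connected. We do not know its shape, nor whether it is unique up to similarities. It would also be interesting to know whether three finite rotations at infinity produce a continuous family of global minimizers asymptotic to $Y$.
\end{rem}

\appendix

\section{A technical lemma}

\noindent The following result provides the ends of the windows used in Section \ref{sec:flat}.

\begin{lem}\label{lem:cone}
Let $(u_n,K_n)$ be global minimizers with $K_n\to\Lambda$, and let $t\in\R$ and $R>0$. For large $n$ there are points $x_n\in K_n$, with $x_n\to(t,0)$, such that
$$|(y-x_n)\cdot e_2|\leq60\,|(y-x_n)\cdot e_1|\quad\text{for all }y\in K_n\cap B_R .$$
\end{lem}

\begin{proof}
By a diagonal argument, it is enough to find such points $x_n$ in $I\times(-1,1)$, for a given bounded open interval $I$. We may assume that $I\times(-1,1)\subset B_R$. Let $\e_n\to0$ be such that $|y_2|\leq\e_n$ on $K_n\cap B_R$, and ${\rm dist}(\cdot,K_n)\leq\e_n$ on $\Lambda\cap B_R$.

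Restrict the measures $\HH^1\res K_n$ and $W(e(u_n))\,dx$ to $I\times(-1,1)$, and let $\nu_n$ and $\sigma_n$ be their images under $y\mapsto y_1$. By (P1) and Lemma \ref{lem:liouville}, $\nu_n(I)\to|I|$ and $\sigma_n(I)\to0$. The set of $p\in I$ for which $\{p\}\times(-1,1)$ contains two or more points of $K_n$ has measure at most $\nu_n(I)/2$. The set where the centered maximal function of $\nu_n$ exceeds $12$ has measure at most $\nu_n(I)/4$. If $\eta_n\to0$ slowly enough, the set where the maximal function of $\sigma_n$ exceeds $\eta_n$ has measure $o(1)$. For large $n$, we can therefore choose $p_n\in I$, at distance at least $|I|/10$ from $\partial I$, such that $\{p_n\}\times(-1,1)$ contains at most one point of $K_n$, and
\begin{equation}\label{eq:maximal}
\nu_n\big((p_n-r,p_n+r)\big)\leq24r,\qquad\sigma_n\big((p_n-r,p_n+r)\big)\leq2\eta_nr\quad\text{for all }r>0 .
\end{equation}

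We claim that, for large $n$, the following holds. For every $y\in K_n\cap B_R$ with $0<d:=|y_1-p_n|\leq\e_n$, there is $y'\in K_n$ such that
$$|y'-y|\leq30d,\qquad|y_1'-p_n|\leq d/2 .$$
Otherwise, take counterexamples along a subsequence and rescale by $d$ around $(p_n,y_2)$. By (P1) and \eqref{eq:maximal}, we obtain in the limit a global minimizer with no elastic energy. Its crack $K^*$ contains one of the points $\pm e_1$, and $\HH^1(K^*\cap\{|x_1|<r\})\leq24r$ for all $r$. By (P2), $K^*$ is a line or a propeller. The bound on the length forces the direction $\tau$ of each of its half-lines to satisfy $|\tau_1|\geq1/24$. Starting from $\pm e_1$, follow $K^*$ so that $|x_1|$ decreases. This can be continued through the vertex of a propeller, because its three directions add up to zero. We reach $\{x_1=0\}$ after a length at most $24$. By Hausdorff convergence this provides a point $y'$, and the claim is proved.

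Iterating the claim, each $y\in K_n\cap B_R$ with $d=|y_1-p_n|\leq\e_n$ lies within distance $60d$ of a point $x_n$ of $K_n\cap(\{p_n\}\times(-1,1))$. Such points $y$ exist, and $x_n$ is unique. For the other points of $K_n\cap B_R$, we have $|(y-x_n)\cdot e_2|\leq2\e_n\leq2|y_1-p_n|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors, A. Beurling: Conformal invariants and function-theoretic null-sets, {\it Acta Math.} {\bf 83} (1950).

\bibitem{ACMM} L. Ambrosio, V. Caselles, S. Masnou, J.-M. Morel: Connected components of sets of finite perimeter and applications to image processing, {\it J. Eur. Math. Soc.} {\bf 3} (2001).

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara: {\it Functions of bounded variation and free discontinuity problems}, Oxford University Press (2000).

\bibitem{BCL} J.-F. Babadjian, A. Chambolle, A. Lemenant: Energy release rate for non smooth cracks in planar elasticity, {\it J. \'Ec. polytech. Math.} {\bf 2} (2015); arXiv:1406.6981.

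\bibitem{BIL} J.-F. Babadjian, F. Iurlano, A. Lemenant: Partial regularity for the crack set minimizing the two-dimensional Griffith energy, {\it J. Eur. Math. Soc.} {\bf 24} (2022).

\bibitem{B} A. Bonnet: On the regularity of edges in image segmentation, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 13} (1996).

\bibitem{BD} A. Bonnet, G. David: Cracktip is a global Mumford--Shah minimizer, {\it Ast\'erisque} {\bf 274} (2001).

\bibitem{BFM} B. Bourdin, G. A. Francfort, J.-J. Marigo: The variational approach to fracture, {\it J. Elasticity} {\bf 91} (2008).

\bibitem{CCI} A. Chambolle, S. Conti, F. Iurlano: Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, {\it J. Math. Pures Appl.} {\bf 128} (2019).

\bibitem{CC} A. Chambolle, V. Crismale: Compactness and lower semicontinuity in $GSBD$, {\it J. Eur. Math. Soc.} {\bf 23} (2021).

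\bibitem{CFM} A. Chambolle, G. A. Francfort, J.-J. Marigo: Revisiting energy release rates in brittle fracture, {\it J. Nonlinear Sci.} {\bf 20} (2010).

\bibitem{CFI} S. Conti, M. Focardi, F. Iurlano: Existence of strong minimizers for the Griffith static fracture model in dimension two, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 36} (2019).

\bibitem{DM} G. Dal Maso: Generalised functions of bounded deformation, {\it J. Eur. Math. Soc.} {\bf 15} (2013).

\bibitem{D} G. David: {\it Singular sets of minimizers for the Mumford--Shah functional}, Birkh\"auser (2005).

\bibitem{D2} G. David: H\"older regularity of two-dimensional almost-minimal sets in $\R^n$, {\it Ann. Fac. Sci. Toulouse Math.} {\bf 18} (2009).

\bibitem{DL} G. David, J.-C. L\'eger: Monotonicity and separation for the Mumford--Shah problem, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 19} (2002).

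\bibitem{De} F. Deangelis: Solution of the Mumford--Shah conjecture, arXiv:2609.26732.

\bibitem{EW} S. Elliott, A. Wynn: Composition operators on weighted Bergman spaces of a half plane, {\it Proc. Edinb. Math. Soc.} {\bf 54} (2011).

\bibitem{FM} G. A. Francfort, J.-J. Marigo: Revisiting brittle fracture as an energy minimization problem, {\it J. Mech. Phys. Solids} {\bf 46} (1998).

\bibitem{FLS} M. Friedrich, C. Labourie, K. Stinson: An epsilon-regularity result for Griffith almost-minimizers in the plane, arXiv:2310.07670.

\bibitem{FLS2} M. Friedrich, C. Labourie, K. Stinson: Strong existence for free discontinuity problems in linear elasticity, {\it SIAM J. Math. Anal.} {\bf 57} (2025).

\bibitem{G} A. A. Griffith: The phenomena of rupture and flow in solids, {\it Philos. Trans. Roy. Soc. London Ser. A} {\bf 221} (1921).

\bibitem{LL2} C. Labourie, A. Lemenant: Epsilon-regularity for Griffith almost-minimizers in any dimension under a separating condition, arXiv:2211.16180.

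\bibitem{LL} C. Labourie, A. Lemenant: Uniform concentration property for Griffith almost-minimizers, arXiv:2312.03614.

\bibitem{LLN} C. Labourie, A. Lemenant, M. Nahon: Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula, arXiv:2611.09562.

\bibitem{Mat} P. Mattila: {\it Geometry of sets and measures in Euclidean spaces}, Cambridge University Press (1995).

\bibitem{Mu} N. I. Muskhelishvili: {\it Some basic problems of the mathematical theory of elasticity}, Noordhoff (1953).

\bibitem{O} OpenAI: Interior regularity of planar Mumford--Shah minimizers, preprint (2026), github.com/openai/math.

\bibitem{P} Ch. Pommerenke: \"Uber die analytische Kapazit\"at, {\it Arch. Math.} {\bf 11} (1960).

\bibitem{Sh} V. A. Sharafutdinov: {\it Integral geometry of tensor fields}, VSP (1994).

\end{thebibliography}

\end{document}
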